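\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mJ}{\mathbf{J}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\init}{\mathrm{(init)}}
\newcommand{\defeq}{\stackrel{\mathrm{def}}{=}}
\SetKwProg{Proc}{procedure}{}{}

\title{Solving MDPs in Time Sublinear in the Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

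\begin{abstract}
We give a randomized algorithm that computes an $\eps$-optimal policy of a
Markov Decision Process (MDP) with discount factor $\gamma$ and $N$ nonzero
transition probabilities in $\Ot(N(1-\gamma)^{-2/3})$ time, with
polylogarithmic dependence on $1/\eps$. No assumption is made on the
transitions. To our knowledge this is the first algorithm for general MDPs
whose running time is nearly linear in $N$ and sublinear in the horizon
$1/(1-\gamma)$. On sparse instances the previous best bounds were the
$\Ot(N(1-\gamma)^{-1})$ of value iteration and the bounds from linear
programming, such as \cite{BLL21}, which are at least quadratic in the number
of states. We obtain the same improvement for stochastic shortest paths and
for average-reward MDPs.

The algorithm is a proximal method that regularizes both the policy and the
values, and whose values only increase. We show that Newton's method solves
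each proximal step from an $\ell_\infty$-ball whose radius does not depend on
the horizon. We reach this ball by local updates, and charge their cost to
the total increase of the values over all steps.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the problem of solving the Bellman equation of a discounted Markov
Decision Process:
\begin{equation}\label{eq:bellman}
v_i=\max_{a\in A_i}\big[r_a+\gamma\, p_a^\top v\big]
\qquad\text{for all } i\in S .
\end{equation}
Here $S$ is a set of $n$ states and $A_i$ is the set of actions at state $i$.
Action $a$ has reward $r_a\in[-M,M]$ and transition probabilities
$p_a\in\R^S_{\ge0}$, and $\gamma\in(0,1)$ is the discount factor. We write
$m$ for the total number of actions and $N=m+\sum_a\nnz(p_a)$ for the size of
the input. The quantity $1/(1-\gamma)$ is called the \emph{horizon}.

Two families of algorithms solve \eqref{eq:bellman} to high accuracy. The
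first treats it as a linear program. Van den Brand, Lee, Liu, Saranurak,
Sidford, Song, and Wang \cite{BLL21} obtained an $\Ot(mn+n^{2.5})$ running
time in this way, which is nearly linear when the transitions are dense and
there are many actions per state. However, these methods take at least $n^2$
time however sparse the input is. MDPs that come from queueing, verification,
or discretized control problems typically have very many states and only a
few transitions per state.

The second family consists of value iteration and its variants. Value
iteration applies the right side of \eqref{eq:bellman} repeatedly and takes
$\Ot(N/(1-\gamma))$ time \cite{Tse90,LDK95}. Sampling improves this bound
when each action has many successors \cite{SWWY18,JKSW24}, but not when
$N=O(m)$. Policy iteration, implemented with a fast directed Laplacian
solver, has the same guarantee as value iteration. Momentum does not help in
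the worst case either: a method that only forms linear combinations of its
iterates and their images under the Bellman operator needs
$\Omega(1/(1-\gamma))$ iterations \cite{GGC23,LR23}.

This leaves a basic question. Can general MDPs be solved in time nearly
linear in the input size and sublinear in the horizon? We show that they can.

\subsection{Our Results}

\paragraph{Discounted MDPs.}
A policy is $\eps$-optimal if its value is within $\eps$ of the optimal value
at every state. Our main result is the following.

\begin{theorem}[Discounted MDP]\label{thm:main}
There is an algorithm that, given a discounted MDP of size $N$ and $\eps>0$,
with high probability computes a deterministic $\eps$-optimal policy and a
vector within $\eps$ of the optimal values in $\ell_\infty$, in time
\[
\Ot\left(\frac{N}{(1-\gamma)^{2/3}}\right).
\]
\end{theorem}

Table~\ref{tab:mdp} compares this with earlier bounds. Theorem~\ref{thm:main}
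improves on value iteration by a factor of $(1-\gamma)^{-1/3}$ for all
parameters, up to logarithms. It improves on \cite{JKSW24} when actions have
fewer than $(1-\gamma)^{-4/3}$ successors on average. For example, if
$N=O(n)$ and the horizon is $\sqrt n$, the best known running time drops from
$\Ot(n^{3/2})$ to $\Ot(n^{4/3})$.

\begin{table}[h]
\centering
\begin{tabular}{|c|l|c|c|}
\hline
\textbf{Year} & \textbf{Method} & \textbf{References} & \textbf{Time}\\
\hline
1990 & Value iteration & \cite{Tse90,LDK95} & $N(1-\gamma)^{-1}$\\
2015 & Interior point method & \cite{LS15,SWWY18} & $(N+n^2)\sqrt n$\\
2018 & Variance reduction & \cite{SWWY18} & $N+m(1-\gamma)^{-3}$\\
2019 & Interior point method & \cite{CLS19} & $m^{\omega}$\\
2021 & Interior point method & \cite{BLL21} & $mn+n^{2.5}$\\
2024 & Truncated variance reduction & \cite{JKSW24} & $N+m(1-\gamma)^{-2}$\\
\hline
2026 & Proximal method & \textbf{This paper} & $N(1-\gamma)^{-2/3}$\\
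\hline
\end{tabular}
\caption{High-accuracy algorithms for general \textbf{discounted MDPs} with
$n$ states, $m$ actions in total, and size $N$. Logarithmic and subpolynomial
factors are omitted, and $\omega\ge2$ is the best known matrix multiplication
exponent.}\label{tab:mdp}
\end{table}

\paragraph{Stochastic shortest paths.}
Our analysis depends only on the horizon of one near-optimal policy, and so
it extends to undiscounted problems. In the stochastic shortest path problem
\cite{BT91}, action $a$ has a cost and ends the process with probability
$1-\|p_a\|_1$. The goal is to minimize the expected total cost.

\begin{theorem}[Stochastic shortest path]\label{thm:ssp}
Suppose that all costs lie in $[1/M,M]$. Suppose also that we are given $H$
such that some deterministic optimal policy takes at most $H$ steps in
expectation from every state. For any $\eps\in(0,1]$, with high probability we
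can compute a policy whose cost is within $\eps$ of optimal from every state
in $\Ot(NH^{2/3})$ time.
\end{theorem}

\paragraph{Average-reward MDPs.}
In the average-reward problem each $p_a$ is a probability vector. If a scalar
$\rho^*$ and a bias vector $b\in\R^S$ satisfy
\begin{equation}\label{eq:average}
\rho^*+b_i=\max_{a\in A_i}\big[r_a+p_a^\top b\big]
\qquad\text{for all } i\in S,
\end{equation}
then $\rho^*$ is the optimal long-run reward per step. Such a pair exists in
every weakly communicating MDP \cite{Put94}.

\begin{theorem}[Average-reward MDP]\label{thm:average}
Suppose that we are given $B$ such that \eqref{eq:average} has a solution
with $\max_i b_i-\min_i b_i\le B$. For any $\eps\in(0,B]$, with high
probability we can compute a policy with average reward at least
$\rho^*-\eps$ from every state in $\Ot(N(B/\eps)^{2/3})$ time.
\end{theorem}

\paragraph{What remains open.}
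We do not obtain nearly linear time for arbitrary discount factors. When the
transitions are dense or the horizon is very long, earlier entries of
Table~\ref{tab:mdp} remain faster. We also do not reach the exponent $1/2$
familiar from accelerated gradient methods, and we prove no lower bound
matching $2/3$.

\subsection{Related Work}

The individual operations in our algorithm are known. The contributions of
this paper are the horizon-free radius of convergence in
Lemma~\ref{lem:newton} and the way in which the operations are combined and
amortized.

\paragraph{Algorithms for MDPs:}
Beyond Table~\ref{tab:mdp}, there is a line of work on solving MDPs exactly;
see for example \cite{Ye11,Sch16,GST26}. Value iteration can be accelerated
under reversibility or other spectral conditions on the transitions
\cite{GGC23,AGQS22}. Deterministic MDPs are linear programs with two
variables per inequality, which admit faster specialized algorithms
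\cite{JKLS25}. The technique of keeping the values monotone and halving the
error in phases is used in \cite{SWWY18}.

\paragraph{Proximal methods:}
Running multiplicative weights at every state, and summing the regrets along
an optimal policy, is due to Even-Dar, Kakade, and Mansour \cite{EKM09}.
Bellman operators regularized by the relative entropy to the previous policy
are studied in \cite{AGK12,NJG17,GSP19}. Shortening the horizon by mixing the
Bellman operator with the previous values is the basis of the $\kappa$-greedy
methods of Efroni, Dalal, Scherrer, and Mannor \cite{EDSM18}. Our proximal
operator applies both regularizations at once.

\paragraph{Newton's method:}
Puterman and Brumelle \cite{PB79} analyzed policy iteration as Newton's
method. With entropy regularization it is known to converge quadratically
near the optimum, in a region that shrinks with $1-\gamma$ \cite{CCC22}. Our
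proof removes this dependence by a law of total variance for Markov chains, a
tool familiar from sample complexity bounds \cite{Sob82,AMK13}.

\paragraph{Local methods and linear system solvers:}
Updating only the states with a large Bellman residual is known as
prioritized sweeping \cite{MA93}. For linear systems it is the backward push
method of \cite{ABC07}, whose charging argument we follow. Our Newton steps
use nearly linear time solvers for directed Laplacians and M-matrices
\cite{CKP16,CKK18,AJSS19} as a black box. This is the only external result
that the proof of Theorem~\ref{thm:main} needs beyond basic facts about MDPs,
and the only use of randomness.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview}
explains the approach. Section~\ref{sec:prox} analyzes the proximal method.
Sections~\ref{sec:local} and~\ref{sec:newton} develop the two tools used to
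compute its steps, and Section~\ref{sec:implement} combines them.
Section~\ref{sec:apps} proves Theorems~\ref{thm:main}, \ref{thm:ssp},
and~\ref{thm:average}.

\section{Preliminaries}\label{sec:prelim}

Inequalities, products, squares, and maxima of vectors are entrywise. Adding
a scalar to a vector adds it to every entry. We count arithmetic operations
on reals, including $\exp$ and $\log$, at unit cost. The notation $\Ot$ hides
factors polylogarithmic in $N$, $M$, $1/\eps$, and the horizon parameters
($1/(1-\gamma)$, $H$, or $B/\eps$). \emph{With high probability} (w.h.p.)
means with probability at least $1-N^{-c}$ for any fixed $c>0$.

\paragraph{MDPs.}
The action sets $A_i$ are nonempty and disjoint. We assume only that
$p_a\ge0$ and $\|p_a\|_1\le1$. Let
\[
Q_a(v)\defeq r_a+\gamma\,p_a^\top v
\qquad\text{and}\qquad
T(v)_i\defeq\max_{a\in A_i}Q_a(v).
\]
The optimal value vector $v^*$ is the unique fixed point of $T$. A policy
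$\pi$ gives a probability distribution $(\pi_a)_{a\in A_i}$ for each state
$i$. Let $\mP_\pi$ be the matrix whose $i$-th row is
$\sum_{a\in A_i}\pi_ap_a^\top$, and let $(r_\pi)_i=\sum_{a\in A_i}\pi_ar_a$.
The value of $\pi$ is $v_\pi=(\mI-\gamma\mP_\pi)^{-1}r_\pi$, and
$v_\pi\le v^*$. The \emph{horizon of $\pi$} is
$\|(\mI-\gamma\mP_\pi)^{-1}\vec1\|_\infty$, which lies in $[1,1/(1-\gamma)]$.
A deterministic policy is \emph{greedy} for $v$ if it picks an action
maximizing $Q_a(v)$ at each state.

\paragraph{Monotone contractions.}
Let $\beta\in[0,1)$. We call $F:\R^S\to\R^S$ a \emph{monotone
$\beta$-contraction} if $x\le y+c$ implies $F(x)\le F(y)+\beta c$ for every
scalar $c\ge0$. Such a map preserves order and contracts $\ell_\infty$
distances, so it has a unique fixed point, denoted $x^F$. We call $x$ a
\emph{subsolution} of $F$ if $x\le F(x)$. The operator $T$ is a monotone
$\gamma$-contraction.

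\begin{fact}\label{fact:sub}
Let $F$ be a monotone $\beta$-contraction.
\begin{enumerate}
\item If $x$ is a subsolution, then $x\le F(x)\le x^F$.
\item If $F(x)\le x+\eta$ for a scalar $\eta\ge0$, then
$x^F\le x+\eta/(1-\beta)$.
\item The maximum of two subsolutions is a subsolution.
\item If $x$ is a subsolution and $\|y-x\|_\infty\le\xi$, then
$y-2\xi/(1-\beta)$ is a subsolution.
\end{enumerate}
\end{fact}
\begin{proof}
For the first item, the iterates $x,F(x),F(F(x)),\dots$ increase and converge
to $x^F$. For the second, let $c\ge0$ be minimal with $x^F\le x+c$. Then
$x^F\le F(x)+\beta c\le x+\eta+\beta c$, so $c\le\eta+\beta c$. The third
item holds because $F$ preserves order. For the fourth, let
$c=2\xi/(1-\beta)$. Since $x\le(y-c)+(c+\xi)$, we have
\[
F(y-c)\ge F(x)-\beta(c+\xi)\ge x-\xi-\beta c\ge y-2\xi-\beta c=y-c.\qedhere
\]
\end{proof}

If $v$ is a subsolution of $T$ and $\pi$ is greedy for $v$, then $v$ is also
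a subsolution of the map $x\mapsto r_\pi+\gamma\mP_\pi x$. Hence
\begin{equation}\label{eq:greedy}
v\le v_\pi\le v^*.
\end{equation}

\paragraph{Linear systems.}
We use the following special case of the M-matrix solver of Ahmadinejad,
Jambulapati, Saberi, and Sidford.

\begin{lemma}[\cite{AJSS19}, building on \cite{CKP16,CKK18}]\label{lem:solver}
Let $\mJ\in\R^{n\times n}_{\ge0}$ have row sums at most $1-\kappa$, where
$\kappa\in(0,1)$. Given $g\in\R^n$ and $\delta\in(0,1/2)$, in
$(n+\nnz(\mJ))\log^{O(1)}(n/(\kappa\delta))$ time one can compute a vector
$y$ that satisfies $\|(\mI-\mJ)y-g\|_2\le\delta\|g\|_2$ with probability at
least $1/2$.
\end{lemma}

The matrix $(\mI-\mJ)^{-1}=\sum_{k\ge0}\mJ^k$ is nonnegative and has row sums
at most $1/\kappa$. Therefore the guarantee of Lemma~\ref{lem:solver} implies
\begin{equation}\label{eq:solver}
\|y-(\mI-\mJ)^{-1}g\|_\infty\le\delta\sqrt n\,\|g\|_\infty/\kappa .
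\end{equation}
The residual can be checked in linear time, and we repeat each call until it
succeeds. Our outputs are thus always correct, and w.h.p.\ every call takes
$\Ot(1)$ attempts.

\section{Overview of Approach}\label{sec:overview}

It suffices to halve the error of a subsolution. In this overview we scale
the initial error to $1$, write $H=1/(1-\gamma)$, and ignore constant and
logarithmic factors.

\subsection{Proximal Method}

We modify the Bellman operator in two ways. First, we replace the maximum
over actions by a softmax of temperature $\tau$, weighted by the current
policy. Second, we stop the process with probability $\kappa$ at each step
and pay out the current value. The result is a smooth operator $F$ with
horizon $1/\kappa$. A proximal step moves the values to the fixed point of
$F$ and moves the policy to the corresponding softmax distribution.

Each modification creates an error in the Bellman equation, but both errors
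telescope over the steps. After $K$ steps the average of the iterates
violates each Bellman inequality by at most $(\tau+\kappa)/K$. Hence
$K\approx(\tau+\kappa)H$ steps are enough. Moreover, the values increase from
step to step and never exceed $v^*$. So each coordinate moves by at most $1$
\emph{in total over all $K$ steps}.

\subsection{Computing a Proximal Step}

Computing the fixed point of $F$ by value iteration takes $1/\kappa$ passes
over the input, which would cancel the gain. We use two other methods.

\paragraph{Newton's method.}
The Jacobian of $F$ is a substochastic matrix, so a Newton step costs
$\Ot(N)$ by Lemma~\ref{lem:solver}. Suppose the current $\ell_\infty$ error
is $D\le\tau$. Linearizing the softmax creates an error of up to $D^2/\tau$
at each state, and inverting the linear system could amplify this by
$1/\kappa$. We show that no amplification occurs. The linearization error at
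a state is bounded by $1/\tau$ times the variance of the error vector over
one transition. Along a trajectory these variances sum to at most $D^2$ in
expectation, regardless of its length. Thus Newton's method converges once
$D\le\tau/4$.

\paragraph{Local value iteration.}
The previous values need not be this close to the fixed point. Although each
coordinate moves little on average, every step may have some coordinates that
move far. We handle these first, by raising one coordinate at a time as long
as its residual exceeds $\eta=\kappa\tau/4$. When no such coordinate remains,
the error is at most $\eta/\kappa=\tau/4$. Each update raises a coordinate by
$\eta$, so each coordinate is updated about $1/\eta$ times over all $K$
steps.

\subsection{Putting Everything Together}

The Newton steps and the local updates together cost
\[
\Ot\left(N(\tau+\kappa)H+\frac{N}{\kappa\tau}\right).
\]
Choosing $\tau\approx\kappa\approx H^{-1/3}$ gives $\Ot(NH^{2/3})$. The
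smoothing is what lets Newton's method converge, and the stopping probability
is what lets a small residual certify a small error.

\section{Proximal Method}\label{sec:prox}

Fix parameters $\tau>0$ and $\kappa\in(0,1/2]$. The policies maintained by
the method give positive probability to every action.

\begin{definition}[Soft value operator]\label{def:soft}
For a policy $\pi>0$ and $v\in\R^S$, define the vector $U_\pi(v)$ and the
\emph{tilted policy} $\pi[v]$ by
\[
U_\pi(v)_i\defeq\tau\log\sum_{a\in A_i}\pi_a\exp\Big(\frac{Q_a(v)}{\tau}\Big),
\qquad
\pi[v]_a\defeq\pi_a\exp\Big(\frac{Q_a(v)-U_\pi(v)_i}{\tau}\Big)
\quad(a\in A_i).
\]
\end{definition}

\begin{definition}[Proximal step]\label{def:step}
For a policy $\pi>0$ and $z\in\R^S$, let
\[
F_{\pi,z}(v)\defeq(1-\kappa)\,U_\pi(v)+\kappa z .
\]
We call $v$ a \emph{$\zeta$-step from $(\pi,z)$} if
$z\le v\le F_{\pi,z}(v)\le v+\zeta$.
\end{definition}

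If $x\le y+c$ with $c\ge0$, then $Q_a(x)\le Q_a(y)+c$ for every $a$, and so
$U_\pi(x)\le U_\pi(y)+c$. Thus $F_{\pi,z}$ is a monotone
$(1-\kappa)$-contraction. The method keeps the following condition on its
current policy $\pi$ and values $z$.

\begin{invariant}\label{inv}
The pair $(\pi,z)$ satisfies $\pi>0$ and $z\le U_\pi(z)$.
\end{invariant}

Under Invariant~\ref{inv}, $z$ is a subsolution of $F_{\pi,z}$. By
Fact~\ref{fact:sub}, the fixed point of $F_{\pi,z}$ is then a $0$-step, so
steps exist. Algorithm~\ref{alg:refine} states the method without saying how
they are computed.

\begin{algorithm}[h]
\caption{Proximal method}\label{alg:refine}
\Proc{\textsc{Refine}$(v^\init,\Delta,H)$}{
$\kappa\leftarrow\frac12H^{-1/3}$,\quad $\tau\leftarrow\kappa\Delta$,\quad
$\zeta\leftarrow\Delta/(16H)$\;
$L\leftarrow\log(2m/(1-\gamma))$,\quad
$K\leftarrow\lceil8\kappa H(L+4)\rceil$\;
$v^{(0)}\leftarrow v^\init-\Delta$\;
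$\pi^{(0)}\leftarrow\frac{1+\gamma}{2}\cdot(\text{a greedy policy for }v^{(0)})
+\frac{1-\gamma}{2}\cdot(\text{the uniform policy})$\;
\For{$t=1,\dots,K$}{
$v^{(t)}\leftarrow$ a $\zeta$-step from $(\pi^{(t-1)},v^{(t-1)})$\;
$\pi^{(t)}\leftarrow\pi^{(t-1)}[v^{(t)}]$\;
}
\Return $v^{(K)}$\;
}
\end{algorithm}

The rest of this section proves the following guarantee.

\begin{lemma}[Error reduction]\label{lem:refine}
Let $H\ge1$ and $\Delta>0$, and let $v^\init$ be a subsolution of $T$ with
$v^*\le v^\init+\Delta$. Then \textsc{Refine} returns a subsolution $v^{(K)}$
of $T$ such that $v_\pi\le v^{(K)}+\Delta/4$ for every policy $\pi$ of
horizon at most $H$.
\end{lemma}

\subsection{Monotonicity}

\begin{lemma}[Basic properties of $U_\pi$]\label{lem:basic}
For every policy $\pi>0$, vector $v$, state $i$, and $a\in A_i$,
\[
Q_a(v)+\tau\log\pi_a\le U_\pi(v)_i\le T(v)_i
\qquad\text{and}\qquad
U_\pi(v)_i\le U_{\pi[v]}(v)_i .
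\]
\end{lemma}
\begin{proof}
The sum defining $U_\pi(v)_i$ is at least any one of its terms and at most
$\exp(T(v)_i/\tau)$. This gives the first claim. For the second, let
$Y=\exp(Q_a(v)/\tau)$ with $a\in A_i$ drawn from $\pi$. Then
\[
\exp\big(U_{\pi[v]}(v)_i/\tau\big)=\frac{\E[Y^2]}{\E[Y]}\ge\E[Y]
=\exp\big(U_\pi(v)_i/\tau\big).\qedhere
\]
\end{proof}

Write $u^{(t)}\defeq U_{\pi^{(t-1)}}(v^{(t)})$. Expanding the definition of a
$\zeta$-step gives
\begin{equation}\label{eq:step}
0\le\kappa\big(v^{(t)}-v^{(t-1)}\big)
\le(1-\kappa)\big(u^{(t)}-v^{(t)}\big)
\le\kappa\big(v^{(t)}-v^{(t-1)}\big)+\zeta .
\end{equation}

\begin{lemma}[Total movement]\label{lem:monotone}
Under the assumptions of Lemma~\ref{lem:refine}, every pair
$(\pi^{(t)},v^{(t)})$ satisfies Invariant~\ref{inv}, every $v^{(t)}$ is a
subsolution of $T$, and
\[
v^{(0)}\le v^{(1)}\le\dots\le v^{(K)}\le v^*\le v^{(0)}+2\Delta .
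\]
\end{lemma}
\begin{proof}
We prove the invariant by induction on $t$. We have
\[
T(v^{(0)})\ge T(v^\init)-\gamma\Delta\ge v^{(0)}+(1-\gamma)\Delta .
\]
At each state, $\pi^{(0)}$ gives a greedy action probability at least
$\frac{1+\gamma}{2}\ge e^{-(1-\gamma)}$. Since $\tau\le\Delta$,
Lemma~\ref{lem:basic} gives
$U_{\pi^{(0)}}(v^{(0)})\ge T(v^{(0)})-(1-\gamma)\tau\ge v^{(0)}$. For
$t\ge1$, Lemma~\ref{lem:basic} and \eqref{eq:step} give
$U_{\pi^{(t)}}(v^{(t)})\ge u^{(t)}\ge v^{(t)}$. Tilting preserves positivity,
so the invariant holds throughout.

By the invariant and Lemma~\ref{lem:basic}, $v^{(t)}\le T(v^{(t)})$. Hence
$v^{(t)}\le v^*\le v^\init+\Delta=v^{(0)}+2\Delta$. The iterates increase by
the definition of a $\zeta$-step.
\end{proof}

\subsection{Convergence}

\begin{lemma}[Average residual]\label{lem:average}
Under the assumptions of Lemma~\ref{lem:refine}, the average
$\bar v=\frac1K\sum_{t=1}^Kv^{(t)}$ satisfies
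$T(\bar v)\le\bar v+\Delta/(4H)$.
\end{lemma}
\begin{proof}
Fix a state $i$ and an action $a\in A_i$. By Definition~\ref{def:soft},
$Q_a(v^{(t)})-u^{(t)}_i=\tau\log(\pi^{(t)}_a/\pi^{(t-1)}_a)$. Since
$\pi^{(0)}_a\ge(1-\gamma)/(2m)$ and $\pi^{(K)}_a\le1$,
\[
\sum_{t=1}^K\big(Q_a(v^{(t)})-u^{(t)}_i\big)
=\tau\log\frac{\pi^{(K)}_a}{\pi^{(0)}_a}\le\tau L=\kappa\Delta L .
\]
Summing \eqref{eq:step} over $t$, and using Lemma~\ref{lem:monotone} and
$\kappa\le1/2$,
\[
\sum_{t=1}^K\big(u^{(t)}_i-v^{(t)}_i\big)
\le2\kappa\big(v^{(K)}_i-v^{(0)}_i\big)+2K\zeta\le4\kappa\Delta+2K\zeta .
\]
Add the two bounds and divide by $K$. As $Q_a$ is affine, we obtain
\[
Q_a(\bar v)-\bar v_i\le\frac{\kappa\Delta(L+4)}{K}+2\zeta
\le\frac{\Delta}{8H}+\frac{\Delta}{8H}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
By Lemma~\ref{lem:monotone}, $v^{(K)}$ is a subsolution of $T$ and
$\bar v\le v^{(K)}$. Let $\pi$ have horizon at most $H$. By
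Lemma~\ref{lem:average},
$r_\pi+\gamma\mP_\pi\bar v\le T(\bar v)\le\bar v+\Delta/(4H)$. The matrix
$(\mI-\gamma\mP_\pi)^{-1}$ is nonnegative with row sums at most $H$, so
\[
v_\pi-\bar v
=(\mI-\gamma\mP_\pi)^{-1}\big(r_\pi+\gamma\mP_\pi\bar v-\bar v\big)
\le\Delta/4.\qedhere
\]
\end{proof}

\section{Local Value Iteration}\label{sec:local}

In this section we approximate the fixed point of $F=F_{\pi,z}$ at a cost
proportional to the distance that the coordinates move. For each state $j$
let
\[
c_j\defeq1+|\{a:(p_a)_j>0\}| .
\]
Since $n\le m$, we have $\sum_jc_j\le N$.

\begin{algorithm}[h]
\caption{Local value iteration}\label{alg:local}
\Proc{\textsc{LocalVI}$(\pi,z,\eta)$}{
$x\leftarrow z$\;
\While{some state $j$ has $F_{\pi,z}(x)_j>x_j+\eta$}{
$x_j\leftarrow x_j+\eta$\;
}
\Return $x$\;
}
\end{algorithm}

\begin{lemma}[Local value iteration]\label{lem:local}
Suppose that $(\pi,z)$ satisfies Invariant~\ref{inv} and $\eta>0$. Then
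\textsc{LocalVI} returns a subsolution $x$ of $F=F_{\pi,z}$ with
$z\le x\le x^F\le x+\eta/\kappa$. It runs in time
\[
O\Big(N+\frac1\eta\sum_{j\in S}c_j(x_j-z_j)\Big).
\]
\end{lemma}
\begin{proof}
\emph{Correctness.} Initially $x=z$ is a subsolution of $F$. An update raises
$x_j$ to a value below $F(x)_j$ and does not decrease any entry of $F(x)$.
Hence $x$ remains a subsolution. By Fact~\ref{fact:sub} we always have
$x\le x^F$, so the loop ends. At that point $F(x)\le x+\eta$, and
Fact~\ref{fact:sub} gives $x^F\le x+\eta/\kappa$.

\emph{Complexity.} We store $Q_a(x)$ for each action and
$Z_i=\sum_{a\in A_i}\pi_a\exp(Q_a(x)/\tau)$ for each state. These give
$F(x)_i=(1-\kappa)\tau\log Z_i+\kappa z_i$ in constant time. We also keep a
doubly linked list of the states that satisfy the loop condition.
Initialization takes $O(N)$ time.

When $x_j$ changes, only the actions with $(p_a)_j>0$ are affected. For each
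such action $a\in A_i$, we update $Q_a(x)$, its term in $Z_i$, and the
membership of $i$ in the list. We then update the membership of $j$. This
takes $O(c_j)$ time, and state $j$ is updated exactly $(x_j-z_j)/\eta$ times.
\end{proof}

\section{Newton's Method}\label{sec:newton}

Again let $F=F_{\pi,z}$. For $x\in\R^S$ define
\[
\mJ_x\defeq(1-\kappa)\,\gamma\,\mP_{\pi[x]} .
\]
This is the Jacobian of $F$ at $x$. It is nonnegative, has row sums at most
$1-\kappa$, and can be formed in $O(N)$ time. The next lemma is the key
estimate. Its bound involves neither $\kappa$ nor $\gamma$.

\begin{lemma}[Horizon-free quadratic convergence]\label{lem:newton}
Let $x$ be a subsolution of $F$ with $x^F\le x+D$, where $0\le D\le\tau$. Let
\[
x^+\defeq x+(\mI-\mJ_x)^{-1}\big(F(x)-x\big).
\]
Then $x^+$ is a subsolution of $F$ and $x^F\le x^++D^2/\tau$.
\end{lemma}

We first bound the linearization error by a one-step variance.

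\begin{lemma}[Linearization error]\label{lem:linearize}
Let $x\in\R^S$ and $\mJ=\mJ_x$. For every $d\in\R^S$ we have
$F(x+d)\ge F(x)+\mJ d$. If $0\le d\le\tau$, then also
\[
F(x+d)\le F(x)+\mJ d+\frac{\mJ(d^2)-(\mJ d)^2}{\tau}.
\]
\end{lemma}
\begin{proof}
Fix a state $i$. Draw $a\in A_i$ from $\pi[x]$ and let $X=\gamma p_a^\top d$.
By Definition~\ref{def:soft},
\[
F(x+d)_i-F(x)_i=(1-\kappa)\,\tau\log\E\big[e^{X/\tau}\big]
\qquad\text{and}\qquad
(\mJ d)_i=(1-\kappa)\,\E[X].
\]
The first claim is Jensen's inequality.

Now suppose $0\le d\le\tau$, so that $X\in[0,\tau]$. Apply the bound
$e^s\le1+s+s^2$, valid for $|s|\le1$, to $s=(X-\E[X])/\tau$. Together with
$\log(1+y)\le y$ this gives
\[
\tau\log\E\big[e^{X/\tau}\big]\le\E[X]+\frac{\E[X^2]-\E[X]^2}{\tau}.
\]
Since $\gamma\|p_a\|_1\le1$, Cauchy--Schwarz gives
$X^2\le\gamma p_a^\top(d^2)$. Hence $(1-\kappa)\E[X^2]\le(\mJ(d^2))_i$.
Finally, $(1-\kappa)\E[X]^2\ge(1-\kappa)^2\E[X]^2=(\mJ d)_i^2$.
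\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:newton}]
Write $\mJ=\mJ_x$ and $g=F(x)-x\ge0$. By Lemma~\ref{lem:linearize},
\[
F(x^+)\ge F(x)+\mJ(x^+-x)=x^+,
\]
so $x^+$ is a subsolution.

Let $e=x^F-x$. By Fact~\ref{fact:sub}, $0\le e\le D$. Let
$b=F(x+e)-F(x)-\mJ e$, which is nonnegative by Lemma~\ref{lem:linearize}.
Since $F(x+e)=x+e$, we have
\begin{equation}\label{eq:superharmonic}
(\mI-\mJ)e=g+b\ge0,
\qquad\text{and therefore}\qquad
x^F-x^+=(\mI-\mJ)^{-1}b .
\end{equation}
By Lemma~\ref{lem:linearize},
\begin{align*}
\tau b\le\mJ(e^2)-(\mJ e)^2
&=(e+\mJ e)\cdot(e-\mJ e)-(\mI-\mJ)(e^2)\\
&\le(\mI-\mJ)\big(2De-e^2\big).
\end{align*}
The last step uses $e+\mJ e\le2D$ and the inequality $e-\mJ e\ge0$ from
\eqref{eq:superharmonic}. Multiplying by the nonnegative matrix
$(\mI-\mJ)^{-1}$ gives
\[
\tau\,(x^F-x^+)\le2De-e^2\le D^2.\qedhere
\]
\end{proof}

\section{Implementing the Proximal Method}\label{sec:implement}

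We now combine the previous sections to prove the following theorem, from
which all of our results follow.

\begin{theorem}\label{thm:general}
Suppose that we are given a discounted MDP, $\eps>0$, and $H\ge1$ such that
some $(\eps/4)$-optimal policy has horizon at most $H$. Then w.h.p., in
$\Ot(NH^{2/3})$ time, we can compute a vector $v$ and a deterministic policy
$\pi$ with $v\le v_\pi\le v^*\le v+\eps$.
\end{theorem}

Algorithm~\ref{alg:step} computes the steps of \textsc{Refine}. Its linear
systems are solved only approximately, so it shifts each Newton iterate down
slightly to keep it a subsolution.

\begin{algorithm}[h]
\caption{Computing a proximal step}\label{alg:step}
\Proc{\textsc{ProxStep}$(\pi,z,\zeta)$}{
$F\leftarrow F_{\pi,z}$,\quad $\xi\leftarrow\kappa\zeta/12$,\quad
$D\leftarrow\tau/4$\;
$x\leftarrow\textsc{LocalVI}(\pi,z,\kappa\tau/4)$\;
\While{$D>\zeta$}{
Compute $y$ with $\|y-(\mI-\mJ_x)^{-1}(F(x)-x)\|_\infty\le\xi$\;
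$x\leftarrow\max\{x,\;x+y-2\xi/\kappa\}$\;
$D\leftarrow D/2$\;
}
\Return $x$\;
}
\end{algorithm}

\subsection{Correctness}

\begin{lemma}\label{lem:stepcorrect}
If $(\pi,z)$ satisfies Invariant~\ref{inv} and $\zeta>0$, then
\textsc{ProxStep} returns a $\zeta$-step from $(\pi,z)$.
\end{lemma}
\begin{proof}
We claim that whenever the loop condition is tested, $x$ is a subsolution of
$F$ with $z\le x$ and $x^F\le x+D$. At the first test this is
Lemma~\ref{lem:local}.

Consider an iteration, so that $\zeta<D\le\tau/4$, and let $x^+$ be the exact
Newton iterate. By Lemma~\ref{lem:newton}, $x^+$ is a subsolution and
$x^F\le x^++D/4$. Since $\|x+y-x^+\|_\infty\le\xi$, Fact~\ref{fact:sub} shows
that $x'=x+y-2\xi/\kappa$ is a subsolution, and hence so is $\max\{x,x'\}$.
Also
\[
x^F\le x'+\frac D4+\xi+\frac{2\xi}{\kappa}
\le x'+\frac D4+\frac\zeta4\le x'+\frac D2 .
\]
This proves the claim. On exit $D\le\zeta$, so
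$z\le x\le F(x)\le x^F\le x+\zeta$.
\end{proof}

\subsection{Complexity}

\begin{lemma}\label{lem:cost}
Under the assumptions of Lemma~\ref{lem:refine}, \textsc{Refine} with steps
computed by \textsc{ProxStep} runs in $\Ot(NH^{2/3})$ time w.h.p.
\end{lemma}
\begin{proof}
There are $K=O(H^{2/3}L)$ steps. By Lemmas~\ref{lem:monotone}
and~\ref{lem:stepcorrect}, Invariant~\ref{inv} holds at the start of each
one. Each policy update takes $O(N)$ time.

\emph{Cost of the Newton steps.} Since $\tau/\zeta=16\kappa H$, each call to
\textsc{ProxStep} makes $O(\log(2H))$ iterations. In each of them the right
side $g=F(x)-x$ satisfies $0\le g\le x^F-x\le\tau$. By \eqref{eq:solver}, it
suffices to call Lemma~\ref{lem:solver} with
\[
\delta=\frac{\kappa\xi}{\tau\sqrt n}=\frac{\kappa}{192H\sqrt n}.
\]
An iteration therefore takes $\Ot(N)$ time, and all iterations together take
$\Ot(NH^{2/3})$ time.

\emph{Cost of local value iteration.} Let $x^{(t)}$ be the output of
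\textsc{LocalVI} in step $t$. \textsc{ProxStep} never decreases $x$, so
$v^{(t-1)}\le x^{(t)}\le v^{(t)}$. By Lemma~\ref{lem:monotone},
\[
\sum_{t=1}^K\big(x^{(t)}-v^{(t-1)}\big)\le v^{(K)}-v^{(0)}\le2\Delta .
\]
The threshold is $\eta=\kappa\tau/4=\kappa^2\Delta/4$. By
Lemma~\ref{lem:local}, all calls to \textsc{LocalVI} together take time
\[
O\Big(KN+\frac{2\Delta}{\eta}\sum_jc_j\Big)
=O\big(KN+N/\kappa^2\big)=\Ot(NH^{2/3}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Start with $v=-\frac{M}{1-\gamma}\vec1$ and $\Delta=\frac{2M}{1-\gamma}$.
Then $v$ is a subsolution of $T$ and $v^*\le v+\Delta$. While $\Delta>\eps$,
replace $v$ by $\textsc{Refine}(v,\Delta,H)$ and halve $\Delta$.

Both properties are preserved. Indeed, let $\pi^\circ$ be an
$(\eps/4)$-optimal policy of horizon at most $H$. By Lemma~\ref{lem:refine},
the new vector $v$ is a subsolution of $T$, and
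\[
v^*\le v_{\pi^\circ}+\frac\eps4\le v+\frac\Delta4+\frac\eps4
\le v+\frac\Delta2 .
\]
At the end we return $v$ and a greedy policy $\pi$ for $v$. The guarantee
follows from \eqref{eq:greedy}. There are $\Ot(1)$ calls to \textsc{Refine},
and Lemma~\ref{lem:cost} bounds the time of each.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Discounted MDPs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every policy has horizon at most $1/(1-\gamma)$. Apply
Theorem~\ref{thm:general} with $H=1/(1-\gamma)$.
\end{proof}

\subsection{Stochastic Shortest Paths}

The running time in Theorem~\ref{thm:general} depends only
polylogarithmically on $1/(1-\gamma)$. We can therefore introduce a discount
factor very close to $1$.

\begin{proof}[Proof of Theorem~\ref{thm:ssp}]
For a policy $\pi$, let $\ell_\pi$ be its vector of one-step costs and let
$C_\pi=\sum_{k\ge0}\mP_\pi^k\ell_\pi$ be its total cost, which may be
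infinite. Let $\pi^*$ be the optimal policy in the statement, so that
$C_{\pi^*}\le HM$. Set
\[
W=HM+1,\qquad\theta=\frac{\eps}{16W^2M},\qquad\gamma=1-\theta .
\]
Consider the $\gamma$-discounted MDP whose rewards are the negated costs, and
write $w_\pi=-v_\pi$ for the discounted cost of $\pi$. Clearly
$0\le w_\pi\le C_\pi$. We claim that
\begin{equation}\label{eq:undiscount}
w_\pi\le W\quad\text{implies}\quad C_\pi\le w_\pi+\eps/8 .
\end{equation}
If $w_\pi\le W$, then since $\ell_\pi\ge1/M$,
\[
(\mI-\mP_\pi)w_\pi=\ell_\pi-\theta\,\mP_\pi w_\pi\ge(1-\theta WM)\,\ell_\pi .
\]
Multiply by $\mP_\pi^k$ and sum over $k$. Every partial sum on the left is at
most $w_\pi$, so $(1-\theta WM)\,C_\pi\le w_\pi$. As $\theta WM\le1/2$, this
gives $C_\pi\le w_\pi+2\theta W^2M$, which is \eqref{eq:undiscount}.

Let $\sigma$ be optimal for the discounted MDP. Then
$w_\sigma\le w_{\pi^*}\le C_{\pi^*}\le W$, and \eqref{eq:undiscount} gives
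\[
w_{\pi^*}\le C_{\pi^*}\le C_\sigma\le w_\sigma+\eps/8 .
\]
So $\pi^*$ is $(\eps/8)$-optimal in the discounted MDP, and its horizon there
is at most $H$. Theorem~\ref{thm:general} with accuracy $\eps/2$ returns a
policy $\pi$ with $w_\pi\le w_\sigma+\eps/2\le C_{\pi^*}+\eps/2\le W$. By
\eqref{eq:undiscount}, $C_\pi\le C_{\pi^*}+\eps$.
\end{proof}

\subsection{Average-Reward MDPs}

We use the known reduction to a discounted problem with horizon $O(B/\eps)$
\cite{WWY22}, and include its short proof.

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Shift $b$ by a constant so that $-B\le b\le0$. Let $\gamma=1-\eps/(2B)$ and
$x=b+\rho^*/(1-\gamma)$. Since $b\le0$, \eqref{eq:average} gives
\[
T(x)_i=\max_{a\in A_i}\big[r_a+\gamma p_a^\top b\big]
+\frac{\gamma\rho^*}{1-\gamma}
\ge\rho^*+b_i+\frac{\gamma\rho^*}{1-\gamma}=x_i .
\]
Hence $v^*\ge x\ge\rho^*/(1-\gamma)-B$. By Theorem~\ref{thm:main}, in
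$\Ot(N(B/\eps)^{2/3})$ time we find a $B$-optimal policy $\pi$ of the
discounted MDP. It satisfies $(1-\gamma)v_\pi\ge\rho^*-\eps$.

Let $\mP^\infty=\lim_{k\to\infty}\frac1k\sum_{j<k}\mP_\pi^j$. This matrix is
stochastic and satisfies $\mP^\infty\mP_\pi=\mP^\infty$. The vector of
average rewards of $\pi$ is therefore
\[
\mP^\infty r_\pi=\mP^\infty(\mI-\gamma\mP_\pi)v_\pi
=(1-\gamma)\,\mP^\infty v_\pi\ge\rho^*-\eps.\qedhere
\]
\end{proof}

\end{document}
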